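\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\newtheorem{claim}{Claim}
\newtheorem*{definition}{Definition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\abs#1{\lvert #1\rvert}
\def\norm#1{\lVert #1\rVert}
\def\inner#1#2{\langle #1,#2\rangle}
\def\calE{\mathcal{E}}
\def\calF{\mathcal{F}}
\def\calJ{\mathcal{J}}
\def\calM{\mathcal{M}}
\def\calP{\mathcal{P}}
\def\calX{\mathcal{X}}
\DeclareMathOperator{\fp}{f.p.}
\DeclareMathOperator{\re}{Re}

\title[Polynomial constraints and hyperbolic motions]
{Polynomial constraints and hyperbolic motions:\\
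factorial multiplicity in the planar N-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Maderna and Venturelli proved that the Newtonian $N$-body problem has a
hyperbolic motion with any given initial configuration, limit shape and
positive energy. We prove that in the plane there are at least
$(N!)^{2/3}$ such motions, all without collisions, and at least six if
$N=3$. The masses, the limit shape and the energy are arbitrary, and the
initial configuration only has to avoid a set of Hausdorff codimension
one. The motions minimize the action under the constraint that a
polynomial in the winding numbers of the pairs of bodies does not vanish.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Consider $N\geq2$ point masses $m_1,\dots,m_N>0$ which attract each other
by Newton's law in a Euclidean space $E$. For a configuration
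$x=(r_1,\dots,r_N)\in E^N$ we write $x_{ij}=r_j-r_i$. The equations of
motion are $\ddot x=\nabla U(x)$, where
\[
U(x)=\sum_{i<j}m_im_j\,\abs{x_{ij}}^{-1}.
\]
The gradient and the norm $\norm{\cdot}$ are those of the mass inner
product. We denote by $\Omega=\{U<+\infty\}$ the set of configurations
without collisions. The \emph{action} of a curve is the integral of
$\frac12\norm{\dot x}^2+U(x)$.

We are interested in the following class of motions, introduced by Chazy
\cite{Cha}.

\begin{definition}
A motion is hyperbolic if $x(t)=ta+o(t)$ as $t\to+\infty$ for some
$a\in\Omega$.
\end{definition}

Such a motion satisfies $\dot x(t)\to a$, so its energy is
$h=\frac12\norm a^2$. The shape of $a$ is called its \emph{limit shape}.

\subsection{Multiplicity of hyperbolic motions}

Our starting point is the following existence theorem.

\begin{theorem*}[2020, Maderna--Venturelli \cite{MV}]
Suppose that $\dim E\geq2$. Given $x_0\in E^N$, $h>0$ and $a\in\Omega$ with
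$\norm a=1$, there is a motion with $x(0)=x_0$ and
$x(t)=\sqrt{2h}\,t\,a+o(t)$.
\end{theorem*}

It is natural to ask how many motions solve this problem. The one found in
\cite{MV} is a geodesic ray of the Jacobi--Maupertuis metric, and for almost
every $x_0$ there is only one such ray \cite{MV2}. For two bodies in the
plane, however, there are in general exactly two solutions, in which the
bodies pass each other on opposite sides. The exception occurs when
$(x_0)_{12}$ is a positive multiple of $a_{12}$. Then the second solution
degenerates into a collision followed by a bounce.

From now on $E$ is the plane, identified with $\C$. Let $p_N$ be the number
of permutations of $N$ objects having no cycle longer than three.
\[
\begin{array}{c|ccccccccc}
N&2&3&4&5&6&7&8&9&10\\ \hline
p_N&2&6&18&66&276&1212&5916&31068&171576
\end{array}
\]
Our main result is the following.

\begin{theorem}\label{thm-main}
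Consider the planar Newtonian $N$-body problem with arbitrary masses. Let
$h>0$ and let $a\in\Omega$ with $\norm a=1$. There is a set $Z\subset E^N$
of Hausdorff dimension at most $2N-1$ such that, for every $x_0\notin Z$,
there are at least
\[
p_N\;\geq\;(N!)^{2/3}
\]
motions without collisions $x:[0,+\infty)\to\Omega$ satisfying
\[
x(0)=x_0\qquad\text{and}\qquad x(t)=\sqrt{2h}\,t\,a+o(t)
\quad\text{as }t\to+\infty .
\]
Any two of them differ in the winding number of some pair of bodies.
\end{theorem}

In particular $Z$ has measure zero. For $N=2$, both the number of motions
and the dimension of $Z$ are optimal. We do not claim that $p_N$ is optimal
for $N\geq3$. The natural bound to aim for is $N!$, and we reach it only
for $N\leq3$ (see Sect.~\ref{s-open}).

The exceptional set is needed only to avoid the bounces already seen in the
two-body problem. If they are allowed, we get a statement for all
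$x_0\in\Omega$.

\begin{definition}[Regularized motion]
A regularized motion is a continuous curve which solves Newton's equations
except at finitely many times, at which all the collisions are binary and
\emph{elastic}. This means that the following quantities have the same limit
from both sides: the velocity of each body that does not collide and, for
each colliding pair, the direction of $x_{ij}$, the internal energy and the
velocity of the center of mass. We write $\nu(x)$ for the number of pairs
that collide along $x$.
\end{definition}

\begin{theorem}\label{thm-reg}
Let $h$ and $a$ be as above. For every $x_0\in\Omega$ there is a set $\calM$
of regularized motions with $x(0)=x_0$ and $x(t)=\sqrt{2h}\,t\,a+o(t)$, such
that $\nu(x)\leq 2N/3$ for all $x\in\calM$ and
\[
\sum_{x\in\calM}2^{\nu(x)}\;\geq\;p_N .
\]
In particular $\calM$ has at least $(N!/2^N)^{2/3}$ elements.
\end{theorem}

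\subsection{Related results}

The theorem of Maderna and Venturelli was extended to other potentials by
Liu, Yan and Zhou \cite{LYZ} and by Yu \cite{Yu2}. Polimeni and Terracini
\cite{PT} obtained it, together with its parabolic and partially hyperbolic
analogues, by minimizing a renormalized action. Their method, which we use
below, was developed further by Berti, Polimeni and Terracini \cite{BPT} and
by Wu \cite{Wu}. Each of these works provides one motion for given data.

The usual way to find more solutions in the plane is to minimize within
homotopy classes. This works well for strong force potentials, for which
collisions have infinite action. See Montgomery \cite{Mon} and, for
hyperbolic scattering, Lie and Yu \cite{LY}. For the Newtonian potential the
basic tool is the following theorem, whose complete proofs are due to
Chenciner \cite{Che} and to Ferrario and Terracini \cite{FT}.

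\begin{theorem*}[2002, Marchal \cite{Mar}]
A curve which minimizes the action on $[t_1,t_2]$ among all the curves with
the same endpoints has no collisions in $(t_1,t_2)$.
\end{theorem*}

This fails under topological constraints. For binary collisions there is a
well-known substitute, the comparison with the direct and indirect Keplerian
arcs (see \cite{FGN,ST}). Larger collisions have mostly been treated with
the help of symmetries or of special masses, as in \cite{FGN,Yu1}. In
dimension at least three, Meng \cite{Meng} has recently proved a mountain
pass version of Marchal's Theorem. We know of no earlier lower bound of
factorial type valid for all masses and all positive energies.

\subsection{The algebraic viewpoint}

We do not try to decide which homotopy classes contain a minimizer without
collisions, since this depends on the data. Instead, let $w=(w_{ij})$ be the
vector of winding numbers of a curve. We fix a polynomial $f$ and minimize
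the action under the constraint
\[
f(w)\neq0 .
\]
Suppose that the minimizers have no collisions for every nonzero $f$ in some
vector space $\calP$. Then no nonzero element of $\calP$ vanishes at the
winding vectors of all the motions so obtained. Hence there are at least
$\dim\calP$ of these motions.

This way of counting is the polynomial method of combinatorics. The closest
instance that we know is the bound of Balister, Bollob\'as, Lee and
Narayanan \cite{BBLN} for line percolation. The space $\calP$ is defined in
Sect.~\ref{s-min}. Sect.~\ref{s-short} provides the deformations that remove
collisions, and its main part concerns triple collisions with arbitrary
masses. The theorems are proved in Sect.~\ref{s-proofs}.

\section{Minimizers under a polynomial constraint}\label{s-min}

In the rest of the paper we write $a$ in place of $\sqrt{2h}\,a$. Thus
$a\in\Omega$ is the prescribed limit velocity. We also fix $x_0\in\Omega$.

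\subsection{The renormalized action}

Let $\calX$ be the set of locally absolutely continuous curves
$x:[0,+\infty)\to E^N$ with $x(0)=x_0$ and $\dot x-a\in L^2$. We say that
$x_n\to x$ weakly if $\dot x_n-\dot x\to0$ weakly in $L^2$. Following
\cite{PT} we define
\[
\calJ(x)=\int_0^{\infty}
\Big(\tfrac12\norm{\dot x-a}^2+U(x)-\frac{U(a)}{1+t}\Big)\,dt .
\]
If two curves agree outside a compact interval, the difference of their
values of $\calJ$ is the difference of their actions on that interval.

\begin{lemma}\label{lem-coercive}
The functional $\calJ:\calX\to\R\cup\{+\infty\}$ is well defined, coercive
and weakly sequentially lower semicontinuous. For $x\in\calX$ the curve
$x(t)/(1+t)$ tends to $a$. If $x_n\to x$ weakly, then
$x_n(t)/(1+t)\to x(t)/(1+t)$ uniformly on $[0,+\infty)$.
\end{lemma}

\begin{proof}
Suppose that $\norm{\dot x-a}_{L^2}\leq R$. By the Cauchy--Schwarz
inequality,
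\[
\norm{x(t)-(1+t)a}\leq\norm{x_0-a}+R\sqrt t .
\]
Weak convergence implies locally uniform convergence, so this gives the last
two assertions. It also gives a constant $C$ such that, for
$t\geq T_R=C(1+R^2)$, the point $x(t)/(1+t)$ lies in a fixed compact ball of
$\Omega$ centered at $a$, and
\[
\Big|U(x(t))-\frac{U(a)}{1+t}\Big|\leq C(1+R)\,t^{-3/2}.
\]
Taking $R=\norm{\dot x-a}_{L^2}$ we get
$\calJ(x)\geq\frac12R^2-U(a)\log(1+T_R)-C'$, which proves coercivity. On
bounded sets the tails of the potential term are uniformly small. Lower
semicontinuity then follows from Fatou's Lemma and from the weak lower
semicontinuity of the $L^2$ norm.
\end{proof}

\subsection{Winding numbers and admissible polynomials}

For $S\subset\{1,\dots,N\}$ let $\calE(S)$ be the set of pairs contained in
$S$, and let $\calE$ be the set of all pairs. For $e=\{i,j\}$ with $i<j$ we
put $x_e=x_{ij}$. We say that $e$ \emph{collides} along a curve $x$ if $x_e$
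vanishes at some time.

If $e$ does not collide along $x\in\calX$, the increment of the argument of
$x_e$ on $[0,+\infty)$ has the form $\theta_e+2\pi w_e(x)$. Here
$\theta_e\in[0,2\pi)$ depends only on $x_0$ and $a$, and $w_e(x)\in\Z$ is
the \emph{winding number} of the pair. We regard a colliding pair as having
all winding numbers.

\begin{definition}
The winding set of $x\in\calX$ is
\[
W(x)=\{\,w\in\Z^{\calE}\mid w_e=w_e(x)
\text{ for every pair $e$ which does not collide along }x\,\}.
\]
\end{definition}

We now define the polynomials that we will use. Their variables are the
$w_e$, also written $w_{ij}=w_{ji}$.

\begin{definition}[Admissible polynomials]
Let $\calP_S$ be the real vector space spanned by the products $\prod_Bf_B$,
where $B$ runs through the blocks of a partition of $S$ into sets of at most
three elements, and
\begin{gather*}
f_{\{i\}}=1,\qquad f_{\{i,j\}}=w_{ij},\\
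f_{\{i,j,k\}}=\alpha_i\,w_{ij}w_{ik}+\alpha_j\,w_{ij}w_{jk}
+\alpha_k\,w_{ik}w_{jk}\quad\text{with}\quad
\alpha_i+\alpha_j+\alpha_k=0 .
\end{gather*}
We write $\calP$ when $S=\{1,\dots,N\}$.
\end{definition}

The monomials of these polynomials are square free. We view each of them as
a graph on $S$. This graph is a forest whose components have at most three
vertices.

\begin{lemma}\label{lem-poly}
We have $\dim\calP=p_N\geq(N!)^{2/3}$. Each space $\calP_S$ is invariant
under translations of the variables. If in $f\in\calP$ we give numerical
values to the variables outside $\calE(S)$, we obtain an element of
$\calP_S$.
\end{lemma}

\begin{proof}
Different partitions give different monomials. A partition with $l$ blocks
of size three contributes $2^l$ to the dimension, and this is the number of
permutations whose orbits are its blocks. Hence $\dim\calP=p_N$. The
inequality is clear for $N\leq2$, and by induction
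\begin{align*}
p_N&=p_{N-1}+(N-1)\,p_{N-2}+(N-1)(N-2)\,p_{N-3}\\
&\geq((N-1)!)^{2/3}\big(2+(N-2)^{2/3}\big)\geq(N!)^{2/3}.
\end{align*}
A translation adds to $f_B$ an affine function of the variables of
$\calE(B)$, and such functions belong to $\calP_B$. This gives the second
assertion. For the third, note that a factor $f_B$ with $B\not\subset S$
becomes a constant if $B\cap S$ has at most one element, and an affine
function of $w_{B\cap S}$ otherwise.
\end{proof}

\begin{remark}\label{rmk-maximal}
Call a monomial of a polynomial \emph{maximal} if it divides no other
monomial of that polynomial. If we give values to some variables that do not
occur in a maximal monomial, its coefficient does not change. The resulting
polynomial is therefore nonzero, and it does not vanish at all integer
points.
\end{remark}

\subsection{Existence and first properties of f-minimizers}

\begin{definition}[$f$-minimizers]
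For a nonzero $f\in\calP$, let $\calX_f$ be the set of curves $x\in\calX$
such that $f$ does not vanish identically on $W(x)$. An $f$-minimizer is a
minimizer of $\calJ$ in $\calX_f$.
\end{definition}

\begin{lemma}\label{lem-exist}
For every nonzero $f\in\calP$ there is an $f$-minimizer. Each $f$-minimizer
has finitely many collision times, and solves Newton's equations at all
other times.
\end{lemma}

\begin{proof}
There are curves with finite $\calJ$ that pass through a total collision,
and they belong to $\calX_f$. Suppose that $x_n\to x$ weakly. By Lemma
\ref{lem-coercive}, a pair which does not collide along $x$ does not collide
along $x_n$ for large $n$, and has the same winding number. Thus
$W(x_n)\subset W(x)$. It follows that $\calX_f$ is weakly sequentially
closed, and the minimum is attained.

Let $x$ be an $f$-minimizer and let $t_0>0$. On $[t_0,t_0+\delta]$, any curve
with the same endpoints as $x$ and smaller action stays at distance
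$O(\sqrt\delta)$ from $x(t_0)$. For small $\delta$, substituting it for $x$
would not change $W(x)$. Indeed, the pairs that collide at $t_0$ still
collide, and for the other pairs $x_e$ stays in a disc which does not contain
$0$. So $x$ minimizes the action with fixed endpoints on $[t_0,t_0+\delta]$,
and likewise on $[t_0-\delta,t_0]$. By Marchal's Theorem the collision times
are isolated. They form a compact subset of $(0,+\infty)$, hence a finite
one. Small variations supported away from these times preserve $W(x)$, which
gives Newton's equations.
\end{proof}

The next theorem is the key to the main results. It is proved in
Sect.~\ref{s-key}.

\begin{theorem}\label{thm-key}
For every nonzero $f\in\calP$, each $f$-minimizer $x$ is a regularized
motion with $\nu(x)\leq2N/3$.
\end{theorem}

\section{Shortcuts of a parabolic collision}\label{s-short}

\subsection{Blow-up}

Let $x$ be an $f$-minimizer with a collision at time $t_0$. Let $S$ be a
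\emph{cluster}, that is, a maximal set of at least two bodies having the same
position at $t_0$. We denote by $E_S$ the space of configurations of $S$ with
center of mass at the origin, and by $U_S$ and $L_S$ the potential and the
Lagrangian of this subsystem. Let $y(t)\in E_S$ be the configuration of $S$
relative to its center of mass at time $t_0+t$.

We use the classical asymptotic estimates in the following form, for which
we refer to \cite[Sects.~6 and 7]{FT}.

\begin{theorem*}[Sundman, Sperling \cite{Spe2}]
At an isolated collision time there is a sequence $\lambda_n\to0^+$ such that
$y_n(t)=\lambda_n^{-2/3}y(\lambda_nt)$ converges, in $C^1$ on compact
subsets of $\R\setminus\{0\}$, to a curve of the form
\[
\bar y(t)=\abs t^{2/3}c^{\pm}\qquad(\pm t\geq0),
\]
where $c^-,c^+\in E_S$ have no collisions and satisfy
$\nabla U_S(c^\pm)=-\frac29c^\pm$.
\end{theorem*}

\begin{definition}[Shortcuts]
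A deformation of $\bar y$ is a curve $\eta:\R\to E_S$ of locally finite
action such that $\eta-\bar y$ is bounded and has derivative
$O(\abs t^{-4/3})$ at infinity. It is a shortcut if
\[
\Delta(\eta)=\int_\R
\big(L_S(\eta,\dot\eta)-L_S(\bar y,\dot{\bar y})\big)\,dt<0 .
\]
\end{definition}

The integrand is $O(\abs t^{-4/3})$ at infinity, so the integral converges.
We define $W(\eta)\subset\Z^{\calE(S)}$ as before, using the increments of
the arguments over $\R$. Let $W'(x)$ be the projection of $W(x)$ on the
variables outside $\calE(S)$.

\begin{lemma}\label{lem-transplant}
For any finite family $\calF$ of shortcuts there is $b\in\Z^{\calE(S)}$ such
that $f$ vanishes on $(b+W(\eta))\times W'(x)$ for all $\eta\in\calF$. In
particular no shortcut satisfies $\eta(0)=0$.
\end{lemma}

\begin{proof}
Cut off $\eta-\bar y$ linearly on $T/2\leq\abs t\leq T$. For large $T$ this
preserves $W(\eta)$ and changes $\Delta(\eta)$ by $O(T^{-1/3})$. So we may
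assume that every $\eta\in\calF$ equals $\bar y$ for $\abs t\geq T$.

On $[-2T,2T]$ let $\eta_n$ be equal to $\eta$ for $\abs t\leq T$, and to
$\bar y+(\abs t/T-1)(y_n-\bar y)$ elsewhere. It has the same endpoints as
$y_n$, and its action tends to that of $\eta$. By Fatou's Lemma the lower
limit of the action of $y_n$ is at least the action of $\bar y$. Hence there
is $\kappa>0$ such that, for large $n$, replacing $y_n$ by $\eta_n$ lowers
the action of $L_S$ by at least $\kappa$.

We scale back and make this replacement in $x$, keeping the center of mass of
$S$ and the other bodies unchanged. Call the new curve $x^\eta$. The
interaction of $S$ with the other bodies is bounded near $t_0$, so
\[
\calJ(x^\eta)-\calJ(x)\leq-\kappa\,\lambda_n^{1/3}+O(\lambda_n).
\]
Fix $n$ large. Then $x^\eta\notin\calX_f$, so that $f$ vanishes on
$W(x^\eta)$, for all $\eta\in\calF$.

The pairs outside $\calE(S)$ keep their collisions and winding numbers. Let
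$e\in\calE(S)$. If $e$ collides along $x$ at a time other than $t_0$, it
collides along every $x^\eta$, and we put $b_e=0$. Otherwise $e$ collides
along $x^\eta$ if and only if it collides along $\eta$. When it does not, the
integer $b_e=w_e(x^\eta)-w_e(\eta)$ is independent of $\eta$, because the
curves $x^\eta$ all agree for $\abs{t-t_0}\geq\lambda_nT$. Thus $W(x^\eta)$
contains $(b+W(\eta))\times W'(x)$.

Finally, if $\eta(0)=0$ then $W(\eta)=\Z^{\calE(S)}$, and $f$ would vanish on
$W(x)$.
\end{proof}

\subsection{Translations and Keplerian arcs}

Multiplying the masses by $\kappa$ and the lengths by $\kappa^{1/3}$
multiplies the action by a constant. So in the rest of this section we assume
that the total mass of $S$ is $2/9$. By Lagrange's identity for the kinetic
energy,
\[
L_S=\sum_{i<j}m_im_j\,\ell(\eta_{ij}),\qquad\text{where}\quad
\ell(r)=\tfrac94\abs{\dot r}^2+\abs r^{-1}.
\]
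This decomposition into Kepler problems was used by Venturelli \cite{Ven} and
by Zhang and Zhou \cite{ZZ}. With our normalization, the mutual distances in
$c^\pm$ are equal to $1$ when $S$ is a pair or when $c^\pm$ is an equilateral
triangle.

\begin{notation}
Suppose that an integral over an unbounded interval, truncated at
$\abs t=T$, equals $CT^{1/3}+I+o(1)$. We call $I$ its \emph{finite part} and
denote it by $\fp\int$. Finite parts are not affected by translations of
time. We put $K(r)=\fp\int_\R\ell(r)\,dt$. Since $K(\bar y_{ij})=0$,
\[
\Delta(\eta)=\sum_{i<j}m_im_j\,K(\eta_{ij}).
\]
We write $u\cdot v$ for the scalar product of two vectors of $E$, and
$\angle(u,v)\in[0,\pi]$ for their angle.
\end{notation}

\begin{lemma}\label{lem-g}
Let $c\neq0$, $\abs q=1$ and $\theta=\angle(c,q)<\pi$. Then
\[
\fp\int_0^\infty\ell(t^{2/3}c+q)\,dt=-\abs c^{-3/2}g(\theta),
\]
where $g$ is decreasing and has positive mean on $[0,\pi)$. Moreover
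$g(0)=3\pi/2$ and
\begin{gather*}
g(30^\circ)>4.46,\qquad g(60^\circ)>3.74,\qquad g(90^\circ)>2.54,\\
g(120^\circ)>0.79,\qquad g(150^\circ)>-1.85 .
\end{gather*}
\end{lemma}

\begin{proof}
The kinetic term has zero finite part. Putting $s=\abs c\,t^{2/3}$ and
$k=\sin(\theta/2)$, we get the formula with
\[
g(\theta)=\frac32\int_0^\infty\sqrt s\,
\Big(\frac1s-\frac1{\sqrt{(1+s)^2-4sk^2}}\Big)\,ds .
\]
We expand in powers of $k^2$ and evaluate the resulting beta integrals. With
$\gamma_n=4^{-n}\binom{2n}n$ this gives
\[
g(\theta)=\frac{3\pi}2\Big(1-\sum_{n\geq1}\frac{2n+1}{2n-1}\,
\gamma_n^2\,k^{2n}\Big)=6\,\mathbf E(k)-3\,\mathbf K(k),
\]
where $\mathbf K$ and $\mathbf E$ are the complete elliptic integrals. Hence
$g$ is decreasing. The mean of $k^{2n}$ is $\gamma_n\leq(\pi n)^{-1/2}$. So
the mean of the sum is at most
$\frac38+\frac53\pi^{-3/2}\sum_{n\geq2}n^{-3/2}<1$. The five inequalities
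follow from the standard values
\[
\begin{array}{c|ccccc}
\theta/2&15^\circ&30^\circ&45^\circ&60^\circ&75^\circ\\ \hline
\mathbf K&1.5981&1.6858&1.8541&2.1565&2.7681\\
\mathbf E&1.5442&1.4675&1.3506&1.2111&1.0764
\end{array}
\]
which are rounded to four decimals.
\end{proof}

The first consequence is Marchal's averaging argument, in the version on a
circle due to Ferrario and Terracini \cite{FT}.

\begin{lemma}\label{lem-split}
For each partition of $S$ into two nonempty sets $S_1$ and $S_2$, there is a
shortcut along which all the pairs of $\calE(S_1)\cup\calE(S_2)$ collide.
\end{lemma}

\begin{proof}
In $\bar y$, translate the bodies of $S_2$ by a constant unit vector $q$, and
move the center of mass back to the origin. The pairs inside $S_1$ or $S_2$
are unchanged. For each of the other pairs, the mean of $K$ with respect to
$q$ is negative by Lemma \ref{lem-g}. So $\Delta<0$ for some $q$.
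\end{proof}

Next we recall the comparison with the two Keplerian arcs.

\begin{lemma}\label{lem-kepler}
If $S$ is a pair $e$ and $c^-\neq c^+$, there are two shortcuts without
collisions and with different winding numbers.
\end{lemma}

\begin{proof}
If a path $r=z^2$ is parametrized so that
$\frac94\abs{\dot r}^2=\abs r^{-1}$, then $\int\ell(r)\,dt$ is six times the
Euclidean length of the path $z$. For $\bar y_e$ on $[-1,1]$ this length is
$2$. Replace this piece by the square of one of the two chords of the unit
circle that join $\sqrt{c_e^-}$ to $\pm\sqrt{c_e^+}$, and shift the rest of
the outgoing ray in time accordingly. Both chords avoid the origin and are
shorter than $2$. The two increments of the argument of $r$ differ by $2\pi$.
\end{proof}

\subsection{Triple collisions}

Here $S=\{1,2,3\}$. Our goal is the following proposition.

\begin{proposition}\label{prop-triple}
Suppose that no shortcut satisfies $\eta(0)=0$. Then there is a finite family
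$\calF$ of shortcuts such that any $F\in\calP_S$ which vanishes on $W(\eta)$
for all $\eta\in\calF$ has degree at most one.
\end{proposition}

By the theorems of Euler and Lagrange, each of $c^-$ and $c^+$ is collinear or
equilateral. We first show that the collinear case needs a dominant mass in
the middle. The instability behind this fact is well known, see
\cite{BS,MMS}.

\begin{lemma}\label{lem-euler}
Under the hypothesis of Proposition \ref{prop-triple}, suppose that
$c\in\{c^-,c^+\}$ is collinear, with body $1$ in the middle. Then
$m_2+m_3\leq m_1/6$, and both $\abs{c_{12}}$ and $\abs{c_{13}}$ lie in
$(0.9,1)$.
\end{lemma}

\begin{proof}
We may assume that $c=c^+$ and that $c$ is real. On the plane of real
configurations in $E_S$, consider the symmetric operator $A$ given by
$\inner{A\xi}\xi=\sum m_im_j\,\xi_{ij}^2\abs{c_{ij}}^{-3}$. We have
$Ac=\frac29c$. Let $\lambda$ be the other eigenvalue, with unit eigenvector
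$\xi$. For real $\varphi\in C_c^\infty(0,+\infty)$, the second variation of
the action at $\bar y$ in the transverse direction
$\sqrt{-1}\,\varphi\,\xi$ is $\int(\dot\varphi^2-\lambda\varphi^2t^{-2})\,dt$.
By hypothesis it is nonnegative. The constant in Hardy's inequality is sharp,
so $\lambda\leq1/4$. Taking the trace of $A$ and putting $\mu_i=\frac92m_i$,
so that $\sum\mu_i=1$, we get
\begin{equation}\label{eq-trace}
\sum_{i<j}(\mu_i+\mu_j)\abs{c_{ij}}^{-3}\leq\tfrac{17}8 .
\end{equation}

Let $\rho_j=\abs{c_{1j}}$ and $d=\rho_2+\rho_3$. For $\{j,k\}=\{2,3\}$, the
equation of central configurations reads
$(\mu_1+\mu_j)\rho_j^{-2}=\rho_j+\mu_k(\rho_k^{-2}-d^{-2})$. It implies
$\rho_j^{-2}>\rho_j$, so $\rho_j<1$ and $d<2$. It can also be written as
\[
(\mu_1+\mu_j)\rho_j^{-3}=1+\mu_k\sigma_k,\qquad\text{where}\quad
\sigma_k=\frac1{\rho_k^2d}+\frac1{\rho_kd^2}\geq\frac34 .
\]
Then \eqref{eq-trace} becomes
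$\mu_2(\sigma_2+d^{-3})+\mu_3(\sigma_3+d^{-3})\leq\frac18$. Therefore
$\mu_2+\mu_3\leq\frac17$, and
$\rho_j^{-3}\leq\frac76\cdot\frac98<(0.9)^{-3}$.
\end{proof}

We also need a few integrals. Let $\beta=B(\frac23,\frac23)=2.053\ldots$,
where $B$ is Euler's beta function.

\begin{lemma}\label{lem-integrals}
Given $u,v\in E$, let
\[
r_0(s)=s^{2/3}v-(1-s)^{2/3}u,\qquad r_\infty(s)=s^{2/3}v-(1+s)^{2/3}u .
\]
\begin{enumerate}
\item[(i)] $\int_0^1\frac94\abs{\dot r_0}^2ds
=3\abs u^2+3\abs v^2+2\beta\,u\cdot v$.
\item[(ii)] $\fp\int_0^\infty\frac94\abs{\dot r_\infty}^2ds
=-3\abs u^2+2\beta\,u\cdot v$.
\item[(iii)] If $\abs u=\abs v=1$ and $\angle(u,v)\geq120^\circ$, then
$\int_0^1\abs{r_0}^{-1}ds\leq1$.
\item[(iv)] If $\abs u=\abs v=1$ and $\angle(u,v)=60^\circ$, then
$\fp\int_0^\infty\abs{r_\infty}^{-1}ds\leq\beta/3-3$.
\item[(v)] If $\abs u,\abs v\in[0.9,1]$ and $\angle(u,v)\geq60^\circ$, then
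$\int_0^1\abs{r_0}^{-1}ds\leq1.77$.
\item[(vi)] If $\abs u,\abs v\in[0.9,1]$ and $\angle(u,v)=180^\circ$, then
$\fp\int_0^\infty\abs{r_\infty}^{-1}ds\leq-0.67$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) and (ii) we expand the squares, and use
\[
\fp\int_0^\infty s^{-1/3}(1+s)^{-1/3}ds=B(\tfrac23,-\tfrac13)=-\beta .
\]

Put $\sigma=s^{2/3}$ and $\tau=(1-s)^{2/3}$. In (iii) we have
$\abs{r_0}^2\geq\sigma^2+\sigma\tau+\tau^2=(2s-1)/(\sigma-\tau)$. This
quotient is symmetric about $s=\frac12$. It is at least $1$, because
$\sigma-\tau$ is convex on $[\frac12,1]$ and agrees with $2s-1$ at both ends.
In (v) we have
$\abs{r_0}^2\geq\frac12(\sigma^2\abs v^2+\tau^2\abs u^2)
\geq0.81\cdot2^{-4/3}>(1.77)^{-2}$.

In (iv) put $t=1+s$ and $\rho=(1-1/t)^{2/3}$. Then
$\abs{r_\infty}^2=t^{4/3}(1-z)$, where $z=\rho(1-\rho)$ is at most $\frac14$
and at most $\rho/t$. Since $(1-z)^{-1/2}\leq1+\frac23z$ on $[0,\frac14]$,
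the finite part is at most
\[
-3+\tfrac23\int_1^\infty t^{-5/3}(1-1/t)^{2/3}\,dt
=-3+\tfrac23B(\tfrac23,\tfrac53)=-3+\beta/3 .
\]

In (vi) put $d=\abs u+\abs v$. By convexity,
$\abs{r_\infty}^{-1}\leq d^{-2}(\abs v\,s^{-2/3}+\abs u\,(1+s)^{-2/3})$. Both
sides have the same leading term at infinity. So the finite part is at most
$-3\abs u\,d^{-2}\leq-0.675$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-triple}]
Let $\alpha_i$ be the coefficient of $w_{ij}w_{ik}$ in $F$, where
$\{i,j,k\}=S$. We know that $\alpha_1+\alpha_2+\alpha_3=0$, and we want the
three coefficients to vanish. There are two ways to get relations among them.
\begin{enumerate}
\item[(a)] If $F$ vanishes on $W(\eta)$, and the pairs $ij$ and $ik$ both
collide along $\eta$, then $\alpha_i=0$.
\item[(b)] Suppose that $F$ vanishes on $W(\eta)$ and $W(\eta')$, and that
$ij$ is the only pair that collides along each of these curves. If their
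winding numbers $w_{ik}$ and $w_{jk}$ differ by $n$ and $n'$ respectively,
then $n\alpha_i+n'\alpha_j=0$.
\end{enumerate}
Both follow from the fact that the coefficient of $w_{ij}$ in $F$ is
$\alpha_iw_{ik}+\alpha_jw_{jk}$ plus a constant.

Once $i,j,k$ are chosen, we describe a deformation by the curves
$u=\eta_{ij}$ and $v=\eta_{ik}$. Thus
\[
\Delta=m_im_j\,K(u)+m_im_k\,K(v)+m_jm_k\,K(v-u).
\]
We write $u^\pm=c^\pm_{ij}$, $v^\pm=c^\pm_{ik}$, $\bar u=\bar y_{ij}$ and
$\bar v=\bar y_{ik}$. Besides translations we will use two constructions.

The \emph{time shift} is the deformation $u=\bar u$, $v(t)=\bar v(t+1)$. The
pairs $ij$ and $ik$ collide, and $K(u)=K(v)=0$. By (i) and (ii) of Lemma
\ref{lem-integrals},
\begin{equation}\label{eq-shift}
K(v-u)=2\beta\,(u^-\cdot v^-+u^-\cdot v^++u^+\cdot v^+)+I^-+I^0+I^+ ,
\end{equation}
where $I^-$, $I^0$ and $I^+$ are the integrals of $\abs{v-u}^{-1}$ over
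$(-\infty,-1]$, $[-1,0]$ and $[0,+\infty)$. The first and the last are finite
parts.

The \emph{bounce} in the direction of a unit vector $q$ is the curve
\[
v_q(t)=
\begin{cases}
\abs{t+1}^{2/3}\,v^-&\text{if } t\leq-1,\\
(t+1)^{2/3}\,q&\text{if } -1\leq t\leq0,\\
q+t^{2/3}\,v^+&\text{if } t\geq0 .
\end{cases}
\]
We will only use it when $\abs{v^+}\geq0.9$. Then Lemma \ref{lem-g} gives
\begin{equation}\label{eq-bounce}
K(v_q)=6-\abs{v^+}^{-3/2}\,g(\angle(q,v^+))>0 .
\end{equation}

In looking for shortcuts we are free to reverse time and to apply linear
isometries of $E$. There are three cases.

\medskip\noindent
\emph{Case 1: $c^-$ and $c^+$ are equilateral, with the same orientation.}
Let $j$ be a body of maximal mass and let $i$ be either of the other two. It
suffices to obtain $\alpha_i=0$. We may assume that $u^-$, $v^-$ and $u^+$
have arguments $0$, $60^\circ$ and $\varphi\in[0,180^\circ]$. Then $v^+$ and
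$v^+-u^+$ have arguments $\varphi+60^\circ$ and $\varphi+120^\circ$.

Let $q$ have argument $150^\circ$ if $\varphi\leq120^\circ$, and $210^\circ$
otherwise. Then $\angle(q,u^-)=150^\circ$. Of the angles that $q$ makes with
$v^+$ and with $v^+-u^+$, one is at most $30^\circ$ and the other is at most
$90^\circ$. Take $u=\bar u$ and $v=v_q$. By Lemmas \ref{lem-integrals} and
\ref{lem-g}, the three time intervals give
\[
K(v-u)\leq\big(\tfrac43\beta-6\big)+\big(7-\sqrt3\,\beta\big)
-g(\angle(q,v^+-u^+)).
\]
Adding \eqref{eq-bounce} we get
\[
K(v)+K(v-u)\leq7-g(30^\circ)-g(90^\circ)-\big(\sqrt3-\tfrac43\big)\beta<0 .
\]
Since $K(u)=0$, $K(v)>0$ and $m_i\leq m_j$, we have $\Delta<0$. Now (a)
applies.

\medskip\noindent
\emph{Case 2: $c^-$ and $c^+$ are equilateral, with opposite orientations.}
We may assume that $c^+$ is the complex conjugate of $c^-$. The three
bisectors of $c^-$ meet at angles of $60^\circ$. So at least two of them make
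an angle $\psi\in[30^\circ,90^\circ]$ with the real axis. It suffices to
obtain $\alpha_i=0$ when $i$ is the vertex of such a bisector. After
reflections in the coordinate axes, and with a suitable choice of $j$ and $k$,
the vectors $u^-$, $v^-$ and $v^--u^-$ have arguments $\theta$,
$\theta+60^\circ$ and $\theta+120^\circ$, where
$\theta=\psi-30^\circ\in[0,60^\circ]$.

If $\theta\geq30^\circ$, then $\angle(u^-,v^+)=2\theta+60^\circ\geq120^\circ$.
For the time shift, \eqref{eq-shift} and Lemma \ref{lem-integrals} give
\[
K(v-u)\leq\beta+1+2(\beta/3-3)<0,
\]
and (a) applies.

If $\theta\leq30^\circ$, take $u=\bar u$ and $v=\bar v+q$, for two unit
vectors $q$. The angles that they make with the asymptotic directions are as
follows.
\[
\begin{array}{c|cccc}
\arg q&v^-&v^+&v^--u^-&v^+-u^+\\ \hline
180^\circ&120^\circ-\theta&120^\circ-\theta&60^\circ-\theta&60^\circ-\theta\\
90^\circ-\theta&\abs{30^\circ-2\theta}&150^\circ&30^\circ+2\theta&150^\circ
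\end{array}
\]
Since $g(120^\circ)>0$ and $g(90^\circ)+g(150^\circ)>0$, both $K(v)$ and
$K(v-u)$ are negative for each choice. So we have two shortcuts. The argument
of $v-u$ increases by $120^\circ-2\theta$ along both. The increment of the
argument of $v$ is $240^\circ-2\theta$ along the first and
$-120^\circ-2\theta$ along the second. Hence (b) applies with $n=1$ and
$n'=0$.

\medskip\noindent
\emph{Case 3: one of the two configurations is collinear.}
We may assume that it is $c^-$, with body $1$ in the middle. By Lemma
\ref{lem-euler}, $c^+$ is either equilateral or collinear with the same body
in the middle. We take $i=1$. The four vectors $u^\pm,v^\pm$ then have norms
in $[0.9,1]$.

Suppose first that $c^+$ is collinear and that
$\varphi=\angle(u^-,u^+)\geq120^\circ$. The vectors $v^\pm$ and
$v^\pm-u^\pm$ have the same direction. Let $q$ be a unit vector at an angle
$\varphi/2$ from both $v^-$ and $v^+$. Take $u=\bar u$, and $v=\bar v+q$ or
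$v=\bar v-q$. All the angles that occur in Lemma \ref{lem-g} are $\varphi/2$
or $180^\circ-\varphi/2$, hence at most $120^\circ$. So we have two
shortcuts, and (b) applies with $n=n'=\pm1$. This gives $\alpha_1+\alpha_j=0$
for $j=2$ and for $j=3$. As the sum of the three coefficients is zero, they
all vanish.

In the remaining situations we will obtain two relations of type (a). One of
the angles $\angle(u^-,v^+)$ and $\angle(v^-,u^+)$ is now at least
$60^\circ$. Indeed, if $c^+$ is collinear then both are equal to
$180^\circ-\varphi$. If $c^+$ is equilateral, their sum is at least
$\angle(u^-,v^-)-60^\circ=120^\circ$. Choose $j$ and $k$ so that
$\angle(u^-,v^+)\geq60^\circ$, and consider the time shift. By
\eqref{eq-shift} and Lemma \ref{lem-integrals},
\[
K(v-u)\leq2\beta\,(-0.81+0.5+0.5)-0.67+1.77+(\beta/3-3)<-0.4
\]
if $c^+$ is equilateral, and
\[
K(v-u)\leq2\beta\,(-0.81+0.5-0.81)+1.77<0
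\]
if $c^+$ is collinear. Hence $\alpha_1=0$.

For the second relation choose $j$ and $k$ again, now with $m_k\leq m_j$. By
Lemma \ref{lem-euler}, $m_k\leq m_1/12$. We may assume that $u^-=\rho$ and
$v^-=-\rho'$ with $\rho,\rho'\in[0.9,1]$. We choose a unit vector $q$ with
$\re q\geq0$ as follows. If $c^+$ is collinear, $q$ is orthogonal to $u^+$.
If $c^+$ is equilateral, we require $\angle(q,u^++v^+)\leq90^\circ$. In the
latter case one of the angles of $q$ with $u^+$ and $v^+$ is at most
$60^\circ$, and the other is at most $120^\circ$.

Take $u=\bar u+q$ and $v=v_q$. The pair $1k$ collides at $t=-1$, and the pair
$jk$ collides at $t=0$. By Lemma \ref{lem-g} and \eqref{eq-bounce},
\[
K(u)+K(v)\leq6-g(90^\circ)
-\min\{2g(90^\circ),\,g(60^\circ)+g(120^\circ)\}<-1 .
\]
It remains to bound $K(v-u)$. The interval $t\geq0$ contributes zero. For
$t\leq-1$ we have $\re(u-v)\geq(\rho+\rho')\abs{t+1}^{2/3}$, so the potential
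term has nonpositive finite part. By (ii) of Lemma \ref{lem-integrals} this
interval contributes at most $-3\rho^2-2\beta\rho\rho'$. On $[-1,0]$ we have
$\re(u-v)\geq\rho\abs t^{2/3}$, and by (i) the contribution is at most
$3\rho^2+3+2\beta\rho+3/\rho$. Therefore
\[
K(v-u)\leq3+3/\rho+2\beta\rho\,(1-\rho')<7 .
\]
Since $K(v)>0$ and $m_k\leq m_j$, we conclude that
\[
\Delta\leq m_1m_j\big(K(u)+K(v)\big)+7m_jm_k
\leq m_1m_j\big(-1+\tfrac7{12}\big)<0 .
\]
Hence $\alpha_k=0$ by (a), and the proof is complete.
\end{proof}

\section{Proof of the main results}\label{s-proofs}

\subsection{Binary ejections}

We need an analytic description of the motions that start from one or several
simultaneous binary collisions. Results of this kind are due to Saari
\cite{Saa} and ElBialy \cite{ElB}. We include a short proof of what we use.

Fix a nonempty set $M$ of disjoint pairs. Near a configuration whose clusters
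are exactly these pairs we have, for $e=\{i,j\}\in M$,
\[
\ddot x_e=-m_e\,x_e\abs{x_e}^{-3}+G_e(x),\qquad m_e=m_i+m_j,
\]
with $G_e$ analytic. We introduce the Levi-Civita variables and the internal
energy,
\[
x_e=z_e^2,\qquad\omega_e=\abs{z_e}^2\dot z_e,\qquad
h_e=\tfrac12\abs{\dot x_e}^2-m_e\abs{x_e}^{-1}.
\]
Let $Y$ collect the positions and velocities of the centers of mass of the
pairs and of the remaining bodies.

Consider a motion that leaves such a collision at $t=0$. By the classical
theory of binary collisions \cite{Spe1}, the quantities $Y$, $\omega_e$,
$h_e$ and $t^{-1/3}z_e$ have finite limits as $t\to0^+$, and the last limit
is not zero. We call the limit $\xi$ of $(Y,(\omega_e,h_e)_{e\in M})$ the
\emph{datum} of the ejection. It is defined up to the signs of the
$\omega_e$. It belongs to the analytic manifold $\Xi_M$ on which
$2\abs{\omega_e}^2=m_e$ and the positions in $Y$ are distinct. We denote by
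$Q(\xi)$ the corresponding collision configuration.

\begin{lemma}\label{lem-eject}
Each $\xi\in\Xi_M$ is the datum of a unique maximal ejection $x_\xi$. The map
$(s,\xi)\mapsto x_\xi(s^3)$ extends analytically to a neighbourhood of $s=0$,
and $x_\xi(s^3)=Q(\xi)+O(s^2)$. Locally in $\xi$, the map
$(t,\xi)\mapsto(x_\xi(t),\dot x_\xi(t))$ is an immersion for small $t>0$.
\end{lemma}

\begin{proof}
Put $t=s^3$ and $z_e=s\zeta_e$. Omitting the index $e$, Newton's equations
become
\[
s\frac{d\zeta}{ds}=\frac{3\omega}{\abs\zeta^2}-\zeta,\qquad
\frac{d\omega}{ds}=\frac{3(hz+\abs z^2\bar zG)}{2\abs\zeta^2},\qquad
\frac{dh}{ds}=\frac{6\re(z\omega\bar G)}{\abs\zeta^2},
\]
together with an analytic equation $dY/ds=O(s^2)$. They are to be taken on
the level $m_e$ of each first integral $2\abs\omega^2-h\abs z^2$.

With $\log s$ as time, this is an analytic vector field in
$(s,\zeta,\omega,h,Y)$. It has a manifold of equilibria, given by $s=0$ and
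$\abs\zeta^2\zeta=3\omega$. The normal eigenvalues are $1$, which is simple,
and $-1$ and $-3$ for each pair. So this manifold is normally hyperbolic. An
orbit tends to one of its points as $s\to0$ if and only if it lies on the
unstable curve of that point. These curves are analytic graphs over $s$, and
they depend analytically on the point. This proves the first two assertions.

At $s=0$ we have $\partial_sz=\zeta\neq0$ and $\partial_\xi z=0$. So
$(s,\xi)\mapsto(z,\omega,h,Y)$ is an immersion near $s=0$. For $s>0$ these
variables are locally smooth functions of $(x,\dot x)$, which gives the last
assertion.
\end{proof}

\begin{remark}\label{rmk-elastic}
Suppose that a regularized motion $x$ leaves a collision at time $t_0$ with
datum $\xi$. Then $x(t_0-t)=x_{\xi^*}(t)$ for small $t>0$, where $\xi^*$ is
obtained from $\xi$ by reversing the velocities in $Y$. In particular the
incoming and outgoing arcs determine each other.
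\end{remark}

The next lemma is the complex form of Chazy's continuity lemma
\cite[Lemma 4.1]{MV}. The analyticity of the limit velocity is due to
Duignan, Moeckel, Montgomery and Yu \cite{DMMY}.

\begin{lemma}\label{lem-chazy}
The set of $\xi\in\Xi_M$ for which $x_\xi$ is hyperbolic is open, and on it
the limit velocity $a^+(\xi)$ is analytic. Each point of this set has a
complex neighbourhood to which $a^+$ and the maps $\xi\mapsto x_\xi(t)$, for
all large $t$, extend holomorphically, and on which
$\dot x_\xi(t)=a^+(\xi)+O(1/t)$ uniformly.
\end{lemma}

\begin{proof}
Let $x_{\xi_0}$ be hyperbolic. Take a small complex ball $V$ of radius $\rho$
centered at $a^+(\xi_0)$. The field $\nabla U$ extends holomorphically to the
sets $tV$, $t>0$, where it is bounded by $Ct^{-2}$. Choose $t_1>3C/\rho$ so
large that $x_\xi(t_1)/t_1$ and $\dot x_\xi(t_1)$ are at distance less than
$\rho/3$ from $a^+(\xi_0)$ when $\xi=\xi_0$. The same then holds for complex
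$\xi$ near $\xi_0$. As long as $x_\xi(t)\in tV$, the velocity changes by at
most $C/t_1<\rho/3$ after time $t_1$. Thus $x_\xi(t)/t$ stays within
$2\rho/3$ of the center of $V$. It follows that the solution exists for all
$t\geq t_1$, with acceleration at most $Ct^{-2}$. So $\dot x_\xi(t)$
converges uniformly at the stated rate, and its limit is holomorphic.
\end{proof}

\subsection{Proof of Theorem \ref{thm-key}}\label{s-key}

\begin{proof}
Let $S$ be a cluster of the $f$-minimizer $x$ at time $t_0$, with blow-up
$\bar y$. Let $\calF$ contain one shortcut from Lemma \ref{lem-split} for
each partition of $S$ into two sets. If $S$ has three elements we add the
shortcuts of Proposition \ref{prop-triple}, whose hypothesis holds by Lemma
\ref{lem-transplant}. If $S$ is a pair and $c^-\neq c^+$ we add those of
Lemma \ref{lem-kepler}. Let $b$ be given by Lemma \ref{lem-transplant}.

Since $x\in\calX_f$, there is $w'\in W'(x)$ such that the polynomial
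$F(w)=f(b+w,w')$ is not zero. By Lemma \ref{lem-poly} it belongs to
$\calP_S$. It vanishes on $W(\eta)$ for all $\eta\in\calF$.

Take a maximal monomial of $F$. If its graph on $S$ were disconnected, all its
pairs would collide along one of the shortcuts of Lemma \ref{lem-split}. This
contradicts Remark \ref{rmk-maximal}. So the graph is connected. Hence either
$S$ has three elements and $F$ has degree two, or $S$ is a pair and $F$ has
degree one. Proposition \ref{prop-triple} excludes the first possibility. In
the second, $F$ cannot vanish at two points, so $c^-=c^+$ by Lemma
\ref{lem-kepler}. We have proved that all the collisions are binary, and that
each pair leaves in the direction from which it came.

We now check the other conditions of elasticity at $t_0$. Consider small
smooth variations, supported near $t_0$, which move the two bodies of each
cluster by the same vector. They preserve $W(x)$ and do not affect the
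singular terms of the action. Hence the centers of mass of the clusters and
the remaining bodies satisfy their equations of motion weakly across $t_0$.
The forces in these equations are bounded, so the velocities are continuous.

Next let $e$ be a cluster and let $\varphi$ be smooth and supported near
$t_0$. Replace $x_e(t)$ by $x_e(t+\epsilon\varphi(t))$, keeping the center of
mass of $e$ and all other bodies unchanged. This also preserves $W(x)$. After
a change of variable in the Kepler action of $e$, the action is seen to be
differentiable at $\epsilon=0$. The vanishing of its derivative reads
\[
\int\big(h_e\,\dot\varphi+(G_e\cdot\dot x_e)\,\varphi\big)\,dt=0 .
\]
Since $G_e\cdot\dot x_e$ is integrable, $h_e$ is continuous across $t_0$. So
$x$ is a regularized motion.

Finally, the restriction of $f$ to $W(x)$ is a nonzero polynomial in the
variables of the colliding pairs. Take one of its maximal monomials. It
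divides a monomial of $f$, so its degree is at most $2N/3$. If $e$ is a
colliding pair, Lemmas \ref{lem-split} and \ref{lem-transplant} show that the
restriction vanishes identically for some value of $w_e$. By Remark
\ref{rmk-maximal}, $w_e$ occurs in our monomial. Thus $\nu(x)\leq2N/3$.
\end{proof}

\subsection{Proof of Theorems \ref{thm-main} and \ref{thm-reg}}

\begin{proof}[Proof of Theorem \ref{thm-reg}]
Let $\calM$ be the set of curves which are $f$-minimizers for some nonzero
$f\in\calP$. By Theorem \ref{thm-key} and Lemma \ref{lem-coercive} they are
regularized motions with the required properties. The elements of $\calP$ are
affine in each variable. So vanishing on $W(x)$ imposes at most $2^{\nu(x)}$
linear conditions on $\calP$. No nonzero $f\in\calP$ satisfies these
conditions for all $x\in\calM$, because $\calM$ contains an $f$-minimizer by
Lemma \ref{lem-exist}. Therefore
$\sum_{x\in\calM}2^{\nu(x)}\geq\dim\calP=p_N$.
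\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
We keep $a$ fixed and let $x_0$ vary. Let $Z$ consist of
$E^N\setminus\Omega$ and of those $x_0\in\Omega$ for which some curve of
$\calM$ has a collision. If $x_0\notin Z$, then each $x\in\calM$ is a motion
without collisions, and $W(x)$ is a point. The previous proof shows that
there are at least $p_N$ different points of this kind. It remains to bound
the Hausdorff dimension of $Z$.

Consider all the $f$-minimizers, for all nonzero $f\in\calP$ and all
$x_0\in\Omega$. Number the collision times of each one backwards, starting
from the last. Let $D_l$ be the set of the ejection data that occur at the
$l$-th collision time. It is a subset of the finite union of the manifolds
$\Xi_M$.

\begin{claim}\label{claim-last}
The set $D_1$ has dimension at most $2N-2$.
\end{claim}

\begin{proof}
Fix $M$. By Lemma \ref{lem-chazy}, the equation $a^+(\xi)=a$ defines an
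analytic subset of an open set of $\Xi_M$, which contains $D_1\cap\Xi_M$. An
analytic set is a countable union of connected analytic submanifolds (see
\cite{BM}). By induction on the dimension, we can choose them so that $Q$ has
constant rank on each. It suffices to show that those of dimension greater
than $2N-2$ do not meet $D_1$.

Suppose that one of them contains the datum $\xi_0$ of the last collision time
$t_0$ of an $f$-minimizer $x$. The values of $Q$ lie in a subspace of
dimension at most $2N-2$. So there is a nonconstant analytic arc
$\xi_\sigma$ through $\xi_0$ along which $Q$ and $a^+$ are constant. Let
$x^\sigma$ be the curve equal to $x$ up to time $t_0$, and to
$x_{\xi_\sigma}(t-t_0)$ afterwards. By Lemmas \ref{lem-eject} and
\ref{lem-chazy} it belongs to $\calX$, and $x^\sigma(t)/(1+t)$ converges
uniformly to $x(t)/(1+t)$ as $\sigma\to0$. It retains all the collisions of
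$x$. Hence $W(x^\sigma)=W(x)$ for small $\sigma$.

Let $\calJ_T$ be the integral defining $\calJ$, truncated at a time $T>t_0$.
In the variable $s=(t-t_0)^{1/3}\geq0$ the integrand of $\calJ_T(x^\sigma)$
is smooth in $(s,\sigma)$. We may thus differentiate and integrate by parts,
which gives
\[
\frac d{d\sigma}\calJ_T(x^\sigma)
=\inner{\dot x^\sigma(T)-a}{\partial_\sigma x^\sigma(T)} .
\]
There is no boundary term at $t_0$, since there $\dot x^\sigma=O(s^{-1})$ and
$\partial_\sigma x^\sigma=O(s^2)$. The identity $a^+(\xi_\sigma)=a$ persists
for small complex $\sigma$. By Lemma \ref{lem-chazy} we have, uniformly for
these $\sigma$,
\[
\dot x^\sigma(T)-a=O(1/T)\qquad\text{and}\qquad x^\sigma(T)-Ta=O(\log T).
\]
Cauchy's estimate then gives $\partial_\sigma x^\sigma(T)=O(\log T)$. Letting
$T\to+\infty$ we see that $\calJ(x^\sigma)$ is constant.

So all the $x^\sigma$ with small $\sigma$ are $f$-minimizers. By Theorem
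\ref{thm-key} they are regularized motions. They have the same incoming arc
at $t_0$ but different outgoing arcs, which contradicts Remark
\ref{rmk-elastic}.
\end{proof}

Let $\Gamma_l$ be the set of the points $(x_{\xi^*}(t),-\dot x_{\xi^*}(t))$
of phase space, with $\xi\in D_l$ and $t>0$ in the domain of $x_{\xi^*}$. By
Remark \ref{rmk-elastic}, it contains the whole arc without collisions by
which any minimizer arrives at its $l$-th collision time.

\begin{claim}
For all $l\geq1$ we have $\dim D_l\leq2N-2$ and $\dim\Gamma_l\leq2N-1$.
\end{claim}

\begin{proof}
We recall that taking the product with an interval raises the Hausdorff
dimension by exactly one. The set $\Gamma_l$ is the image of a subset of
$\R\times D_l$ under a smooth map. So the bound for $D_l$ implies the bound
for $\Gamma_l$.

If $\xi\in D_{l+1}$, then $(x_\xi(t),\dot x_\xi(t))\in\Gamma_l$ for all small
$t>0$. So $D_{l+1}$ is a countable union of sets $D$ such that, for some
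$\epsilon>0$, the immersion of Lemma \ref{lem-eject} sends
$(0,\epsilon)\times D$ into $\Gamma_l$. Immersions preserve Hausdorff
dimension. So the bound for $\Gamma_l$ implies the bound for $D_{l+1}$. The
induction starts by Claim \ref{claim-last}.
\end{proof}

A minimizer has finitely many collision times. Thus every point of
$Z\cap\Omega$ lies in the projection of some $\Gamma_l$ to $E^N$. As
$E^N\setminus\Omega$ has dimension $2N-2$, we conclude that
$\dim Z\leq2N-1$.
\end{proof}

\section{Open questions on multiplicity}\label{s-open}

In the space $\calP$, a block of $k$ bodies carries $(k-1)!$ independent
polynomials when $k\leq3$, and none when $k\geq4$. If all blocks carried
$(k-1)!$ polynomials, the dimension would be the number of all permutations.

\begin{question}
Does Theorem \ref{thm-main} hold with $N!$ in place of $p_N$?
\end{question}

We have not been able to decide this. Lemmas \ref{lem-transplant} and
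\ref{lem-split} hold for clusters of any size. What is missing is an analogue
of Proposition \ref{prop-triple} for four or more bodies. Our proof of that
proposition relies on the explicit list of the central configurations of
three bodies.

\begin{question}
Is there a lower bound of factorial type when $\dim E\geq3$?
\end{question}

Our theorems apply in any dimension when $x_0$ and $a$ lie in a common plane.
For general data the method does not apply, since $\Omega$ is then simply
connected. Already for two bodies in space, the second solution is in general
a saddle point of the action.

\begin{thebibliography}{99}

\bibitem{BBLN} P. Balister, B. Bollob\'as, J. Lee and B. Narayanan,
\emph{Line percolation}, Random Structures Algorithms 52 (2018).

\bibitem{BS} V. Barutello and S. Secchi, \emph{Morse index properties of
colliding solutions to the $N$-body problem}, Ann. Inst. H. Poincar\'e Anal.
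Non Lin\'eaire 25 (2008).

\bibitem{BPT} D. Berti, D. Polimeni and S. Terracini, \emph{Expansive
solutions and the boundary at infinity for the homogeneous $N$-body problem},
arXiv:2604.14948.

\bibitem{BM} E. Bierstone and P. Milman, \emph{Semianalytic and subanalytic
sets}, Publ. Math. IH\'ES 67 (1988).

\bibitem{Cha} J. Chazy, \emph{Sur l'allure du mouvement dans le probl\`eme
des trois corps quand le temps cro\^it ind\'efiniment}, Ann. Sci. \'Ecole
Norm. Sup. 39 (1922).

\bibitem{Che} A. Chenciner, \emph{Action minimizing solutions of the
Newtonian $n$-body problem: from homology to symmetry}, Proc. ICM Beijing,
Vol. III (2002).

\bibitem{DMMY} N. Duignan, R. Moeckel, R. Montgomery and G. Yu,
\emph{Chazy-type asymptotics and hyperbolic scattering for the $n$-body
problem}, Arch. Ration. Mech. Anal. 238 (2020).

\bibitem{ElB} M. S. ElBialy, \emph{Collision-ejection manifold and collective
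analytic continuation of simultaneous binary collisions in the planar
$N$-body problem}, J. Math. Anal. Appl. 203 (1996).

\bibitem{FT} D. Ferrario and S. Terracini, \emph{On the existence of
collisionless equivariant minimizers for the classical $n$-body problem},
Invent. Math. 155 (2004).

\bibitem{FGN} G. Fusco, G. F. Gronchi and P. Negrini, \emph{Platonic
polyhedra, topological constraints and periodic solutions of the classical
$N$-body problem}, Invent. Math. 185 (2011).

\bibitem{LY} J. Lie and G. Yu, \emph{Hyperbolic scattering in the planar
$n$-body problem with homogeneous strong force potentials}, arXiv:2611.02781.

\bibitem{LYZ} J. Liu, D. Yan and Y. Zhou, \emph{Existence of hyperbolic
motions to a class of Hamiltonians and generalized $N$-body system via a
geometric approach}, Arch. Ration. Mech. Anal. 247 (2023).

\bibitem{MV} E. Maderna and A. Venturelli, \emph{Viscosity solutions and
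hyperbolic motions: a new PDE method for the $N$-body problem}, Ann. of Math.
192 (2020).

\bibitem{MV2} E. Maderna and A. Venturelli, \emph{Uniqueness of hyperbolic
Busemann functions in the Newtonian $N$-body problem}, arXiv:2410.23164.

\bibitem{Mar} C. Marchal, \emph{How the method of minimization of action
avoids singularities}, Celestial Mech. Dynam. Astronom. 83 (2002).

\bibitem{Meng} Z. Meng, \emph{Collision-free mountain passes in the spatial
$N$-body problem}, arXiv:2612.48851.

\bibitem{MMS} R. Moeckel, R. Montgomery and H. S\'anchez Morgado, \emph{Free
time minimizers for the three-body problem}, Celestial Mech. Dynam. Astronom.
130 (2018).

\bibitem{Mon} R. Montgomery, \emph{The $N$-body problem, the braid group, and
action-minimizing periodic solutions}, Nonlinearity 11 (1998).

\bibitem{PT} D. Polimeni and S. Terracini, \emph{On the existence of minimal
expansive solutions to the $N$-body problem}, Invent. Math. 238 (2024).

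\bibitem{Saa} D. Saari, \emph{The manifold structure for collision and for
hyperbolic-parabolic orbits in the $n$-body problem}, J. Differential
Equations 55 (1984).

\bibitem{ST} N. Soave and S. Terracini, \emph{Avoiding collisions under
topological constraints in variational problems coming from celestial
mechanics}, arXiv:1404.2490.

\bibitem{Spe1} H. J. Sperling, \emph{The collision singularity in a perturbed
two-body problem}, Celestial Mech. 1 (1969).

\bibitem{Spe2} H. J. Sperling, \emph{On the real singularities of the
$N$-body problem}, J. Reine Angew. Math. 245 (1970).

\bibitem{Ven} A. Venturelli, \emph{Une caract\'erisation variationnelle des
solutions de Lagrange du probl\`eme plan des trois corps}, C. R. Acad. Sci.
Paris S\'er. I 332 (2001).

\bibitem{Wu} Y. Wu, \emph{Rigidity and existence of profiled expansive
solutions of the $N$-body problem with homogeneous potentials},
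arXiv:2611.11945.

\bibitem{Yu1} G. Yu, \emph{Shape space figure-8 solution of three body
problem with two equal masses}, arXiv:1507.02892.

\bibitem{Yu2} G. Yu, \emph{Hyperbolic motions in the $N$-body problem with
homogeneous potentials}, arXiv:2405.17783.

\bibitem{ZZ} S. Zhang and Q. Zhou, \emph{A minimizing property of Lagrangian
solutions}, Acta Math. Sin. (Engl. Ser.) 17 (2001).

\end{thebibliography}

\end{document}
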